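\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bD{\mathbb{D}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GW}{GW}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Open and closed invariants of log Calabi-Yau manifolds]{Open and closed Gromov-Witten invariants of log Calabi-Yau manifolds, with applications to SYZ mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a smooth affine log Calabi-Yau variety, of any dimension, which contains a dense algebraic torus. We prove that the open Gromov-Witten invariants of the SYZ fibers of $U$ that lie far from the walls are equal to counts of closed rational curves. It follows that the generating functions of holomorphic disks are the theta functions of the Keel-Yu mirror algebra. This determines the mirror superpotential of a Fano compactification of $U$. For cluster varieties, it identifies disk counts with counts of broken lines.
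\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $N\cong\bZ^n$ be a lattice with dual $M$, and let $T=N\otimes\bC^*$. We write $z^\mu$ for the character given by $\mu\in M$ and $w\mapsto w^m$ for the cocharacter given by $m\in N$. Throughout, $U$ is a smooth affine variety containing $T$ as a Zariski open subset, such that
$$\Omega=d\log z_1\wedge\ldots\wedge d\log z_n$$
extends to a nowhere vanishing form on $U$. This is the class of log Calabi-Yau varieties studied by Keel and Yu \cite{KY}. It includes the smooth affine cluster varieties. Let $E_1,\ldots,E_r$ be the components of the divisor $E=U\setminus T$, and define $\nu_j\in N$ by $\langle\mu,\nu_j\rangle=\mathrm{ord}_{E_j}z^\mu$. For $d\in\bZ_{\geq0}^r$ put $\nu(d)=\sum_jd_j\nu_j$. The \emph{SYZ fibers} are the tori $L_x=\Log^{-1}(x)$, where
$$\Log:T\to N_\bR,\qquad\langle\mu,\Log z\rangle=-\log|z^\mu|.$$

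Disk counts for $L_x$ jump when $x$ crosses a wall. We say that a statement holds for \emph{general} $x$ if there are a finite set $\cA\subset M\setminus\{0\}$ and a number $R$ such that it holds whenever $|\langle\mu,x\rangle|>R$ for all $\mu\in\cA$. The components of this region are convex, and we call them \emph{chambers}. Both $\cA$ and $R$ may depend on the curve classes in the statement, since the walls for all classes together can be dense. For general $x$, the torus $L_x$ is special Lagrangian for a K\"ahler form on any given smooth projective compactification of $U$ (Lemma \ref{kahler}).

A holomorphic map $f$ from a punctured Riemann surface to $U$ has \emph{order} $m\in N$ at a point or puncture if, in a local coordinate $w$ centered there, $f(w)=w^mh(w)$ with $h$ holomorphic and $T$-valued near $0$. We call $h(0)$ the \emph{leading coefficient}. The \emph{degree} of $f$ is the vector $d\in\bZ^r_{\geq0}$ of its intersection numbers with the $E_j$. Let $\bD$ be the closed unit disk. A \emph{disk of type $(m,d)$} is a holomorphic map $u:\bD\setminus\{0\}\to U$ of degree $d$, with order $m$ at $0$ and with $u(S^1)\subset T$. Its boundary has class $m+\nu(d)\in N=H_1(T,\bZ)$.

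For $m\neq0$, such a disk meets the divisor at infinity determined by $m$ at one point, with prescribed tangency. For general $x$ and $p\in L_x$, the disks of type $(m,d)$ with $u(S^1)\subset L_x$ and $u(1)=p$ form a compact space of virtual dimension zero (Section \ref{sec4}). Their virtual count is the open Gromov-Witten invariant
$$c(L_x;m,d)\in\bZ.$$
It depends only on the chamber of $x$.

On the closed side, let $k\geq2$, let $m_1,\ldots,m_k\in N\setminus\{0\}$, and fix distinct points $b_0,\ldots,b_k\in\bP^1$. Let $\cM_p$ be the set of maps
$$f:\bP^1\setminus\{b_1,\ldots,b_k\}\to U$$
of degree $d$, with order $m_i$ at $b_i$ and with $f(b_0)=p\in T$. It is empty unless $\sum_im_i+\nu(d)=0$. For Zariski general $p$ it is a finite set of unobstructed curves. Its cardinality
$$\GW(m_1,\ldots,m_k;d)$$
is the closed invariant, with one point constraint, that is used in \cite{KY}. Our main result is the following formula.

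\begin{thm}\label{main_thm}
Suppose that $\sum_im_i+\nu(d)=0$, and let $B_1,\ldots,B_k$ be disjoint neighborhoods of $b_1,\ldots,b_k$. For general $x$ and every $p\in L_x$, each curve in $\cM_p$ meets $E$ only at points of $\bigcup_iB_i$. For each decomposition $d=d^1+\ldots+d^k$ we have
$$\#\{f\in\cM_p:\ f|_{B_i}\textrm{ has degree }d^i\textrm{ for all }i\}=\prod_{i=1}^kc(L_x;m_i,d^i).$$
In particular,
$$\GW(m_1,\ldots,m_k;d)=\sum_{d^1+\ldots+d^k=d}\ \prod_{i=1}^kc(L_x;m_i,d^i).$$
\end{thm}

Take $k=2$, $m_1=m$, $m_2=-m-\nu(d)$ and $d^2=0$. The theorem then says that the single open invariant $c(L_x;m,d)$ is the number of rational curves through $p$, with orders $m_1$ and $m_2$, which miss $E$ near $b_2$. (If $m+\nu(d)=0$, the invariant vanishes.) So all the open invariants are nonnegative. They are also given by an explicit recursion in the numbers $\GW$ with $k\leq3$ (Theorem \ref{recursion}).

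The motivation comes from mirror symmetry. In the SYZ approach \cite{SYZ,A07}, the mirror is glued from charts on which functions are generating series of holomorphic disks. Gross and Siebert \cite{GS} and Keel and Yu \cite{KY} construct mirrors from closed curves instead, and the two constructions are expected to agree. We show that the generating series of the numbers $c(L_x;m,d)$ are the theta functions of the Keel-Yu mirror algebra (Theorem \ref{mirror}). Johnston \cite{J} has identified that algebra with the one of Gross and Siebert. If $U$ is the complement of an anticanonical divisor in a Fano manifold, the mirror superpotential is the sum of the theta functions of the boundary components (Theorem \ref{fano}). For cluster varieties, the disks reproduce the broken lines and the wall-crossing maps of Gross, Hacking, Keel and Kontsevich (Corollary \ref{cluster}).

Disk counts for toric fibers were found by Cho and Oh \cite{CO} in the Fano case, by Chan \cite{C} for $\bP(K_Y\oplus\mathcal{O}_Y)$, and by Chan, Lau, Leung and Tseng \cite{CLLT} in the semi-Fano case. Fibrations whose walls do not scatter were treated in \cite{A07,CLL,AAK}. In the presence of scattering, the general results that we know of are for surfaces; see Bardwell-Evans, Cheung, Hong and Lin \cite{BCHL} and Venugopalan and Woodward \cite{VW}. In higher dimensions there are mutation formulas \cite{PT} and computations for particular tori in flag manifolds \cite{NNU,YY}. For monotone tori, Tonkonog \cite{T} expresses the constant terms of powers of the superpotential by closed invariants, a statement similar to the last formula of Theorem \ref{main_thm}.

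The idea of closing up a disk by a standard disk that leaves in the opposite direction is due to Chan \cite{C}. It reappears as the toric tail condition of \cite{KY}. In our situation the boundary of a disk is not an orbit of a circle subgroup, so the two disks do not fit together. We therefore deform the Lagrangian boundary condition, through nonlocal Fredholm conditions, into the condition that they do. Compactness along the deformation comes from a quantitative version, over $\bC$, of the tropical argument in \cite{KY} that twigs lie in walls. We need $U$ to be affine and to contain $T$. We do not treat sphere bubbles in the boundary of a non-Fano compactification, which are the source of the corrections in \cite{C,CLLT}.

Section \ref{sec2} recalls the degree theory that we use. Section \ref{sec3} collects elementary facts about $U$. Theorem \ref{main_thm} is proved in Section \ref{sec4}, and the applications are given in Section \ref{sec5}.

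\section{Degrees of Fredholm maps}\label{sec2}

All our moduli spaces will be compact and will consist of maps from smooth domains without automorphisms. Their virtual counts are therefore ordinary degrees. An \emph{orientation} of a Fredholm map means an orientation of its determinant line bundle.

\begin{thm}[see \cite{BF}]\label{degree}
Let $\Phi$ be a smooth oriented Fredholm map of index zero between Banach manifolds, and suppose that $\Phi^{-1}(p)$ is compact. Then there is an integer $\deg(\Phi,p)$, depending only on $\Phi$ near $\Phi^{-1}(p)$, with the following properties.
\begin{enumerate}
\item[(1)] If $p$ is a regular value, it is the signed count of $\Phi^{-1}(p)$.
\item[(2)] It is multiplicative under products of maps.
\item[(3)] It is constant along an oriented homotopy $(\Phi_s,p_s)$, $s\in[0,1]$, for which $\{(s,u):\Phi_s(u)=p_s\}$ is compact.
\end{enumerate}
\end{thm}

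A holomorphic Fredholm map has a canonical orientation, for which every regular point counts $+1$.

\begin{thm}[Forstneri\v{c} \cite{F}]\label{banach}
For a complex manifold $V$, the holomorphic maps $u:\bD\to V$ of Sobolev class $W^{2,2}$ form a complex Banach manifold $\cH(V)$. Its tangent space at $u$ is the space of holomorphic sections of $u^*TV$ of the same class.
\end{thm}

Put $\cH=\cH(N_\bC)$. This is the Lie algebra of the abelian group $\cH(T)$. For a loop $\psi:S^1\to N_\bC$ write $\psi=\psi_++\psi_-$, where $\psi_+$ contains the nonnegative Fourier modes and $\psi_-$ the negative ones. Write $\psi^*(w)=\overline{\psi(1/\bar w)}$.

Let $G:S^1\to GL(N_\bC)$ be a loop of class $W^{3/2,2}$ whose determinant has winding number zero. For $s\in[0,1]$ define $A_s:\cH\to\cH$ by
\begin{equation}\label{As}
A_s\xi=\psi_++s\big(\psi_-^*-\psi_-^*(1)+\psi_-(1)\big),\qquad\psi=G\xi.
\end{equation}
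Then $A_1\xi$ is the unique element of $\cH$ which has the same real part on $S^1$ as $G\xi$ and the same value at $1$. So $A_1$ is the Riemann-Hilbert problem with boundary condition $G\xi\in\sqrt{-1}N_\bR$ and a point constraint at $1$. Its determinant line has a standard orientation, defined by the given trivialization of the boundary condition (Chapter 8 of \cite{FOOO}). This orientation is continuous in $G$ and is positive for $G=1$.

\begin{lem}\label{orientation}
Each $A_s$ is Fredholm of index zero. The complex orientation of $A_0$, transported along the path $A_s$, gives the standard orientation of $A_1$.
\end{lem}
\begin{proof}
The operator $A_0$ is a Toeplitz operator, and its index is minus the winding number of $\det G$. The Hankel operator $\xi\mapsto(G\xi)_-$ is compact, hence so is $A_s-A_0$. The loops $G$ form a connected space, and both orientations are continuous in $G$. They agree for $G=1$, where every $A_s$ is the identity.
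\end{proof}

Virtual counts of disks are usually defined by the operator $\bar\partial$ on the space of maps that satisfy the boundary and point conditions. We shall instead impose these conditions on the space of holomorphic maps. The two degrees are equal. Indeed, on the space of all maps, $\bar\partial$ is a submersion, and so is the map defining the boundary and point conditions. Both degrees are therefore the degree of this pair of maps. Signs are normalized so that the basic disks of \cite{CO} count $+1$.

\section{A class of log Calabi-Yau manifolds}\label{sec3}

Fix a smooth projective compactification $X$ of $U$.

\begin{lem}\label{amoeba}
Let $F\neq0$ be a Laurent polynomial. There is a constant $C$ such that, if $F(z)=0$, then $|\langle\mu-\mu',\Log z\rangle|\leq C$ for two distinct exponents $\mu,\mu'$ of $F$. In particular, a proper closed subvariety of $T$ is disjoint from $L_x$ for general $x$.
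\end{lem}
\begin{proof}
If $F$ has $l$ terms, then at a zero of $F$ the largest term is at most $l$ times the second largest in absolute value.
\end{proof}

The next lemma uses a standard gluing of potentials, as in \cite{WN}.

\begin{lem}\label{kahler}
Let $\mathcal{L}$ be an ample line bundle on $X$. For general $x$, the torus $L_x$ is Lagrangian for a K\"ahler form in the class $c_1(\mathcal{L})$, and $\Omega$ has constant phase on it.
\end{lem}
\begin{proof}
After replacing $\mathcal{L}$ by a power, choose a section $\sigma\neq0$ such that $\sigma,\sigma z_1,\ldots,\sigma z_n$ are all holomorphic and vanish on $X\setminus T$. Choose a metric on $\mathcal{L}$ with positive curvature form $\omega_0$. The function
$$\psi=\log\Big(\|\sigma\|^2+\sum_i\|\sigma z_i\|^2\Big)$$
tends to $-\infty$ along $\{\sigma=0\}$. Elsewhere it is smooth, and $\omega_0+dd^c\psi$ is the Fubini-Study form $dd^c\log(1+\sum_i|z_i|^2)$, for which the tori $L_x$ are Lagrangian. For general $x$, the section $\sigma$ has no zero on $L_x$. Let $\psi'$ be a regularized maximum of $\psi$ and a very negative constant. Then $\omega_0+dd^c\psi'$ is a K\"ahler form on $X$ and equals the Fubini-Study form near $L_x$. The claim about $\Omega$ is clear.
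\end{proof}

For $m\neq0$, let $T_m=T\sqcup\Delta_m$ be the toric variety of the ray through $m$. The functions on the divisor $\Delta_m$ are the Laurent polynomials with exponents in $m^\perp$.

\begin{lem}\label{boundary}
For each $m\neq0$ there is a Laurent polynomial $F_m\neq0$, with exponents in $m^\perp$, such that the birational map $\pi:T_m\dashrightarrow X$ is defined along $\Delta_m^\circ=\{F_m\neq0\}\subset\Delta_m$ and maps it into $X\setminus U$. Consequently:
\begin{enumerate}
\item[(1)] Gluing $U$ and $T\sqcup\Delta_m^\circ$ along $T$ gives a Hausdorff complex manifold $U_m$, and $\Omega$ trivializes the determinant of $TU_m(-\log\Delta_m^\circ)$.
\item[(2)] Let $\gamma:(\bC,0)\to U$ be an arc with $\gamma(0)\in E$, not contained in $E$, and let $d'$ be its degree at $0$. Then its order $m=\nu(d')$ is nonzero, and $F_m$ vanishes at its leading coefficient.
\end{enumerate}
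\end{lem}
\begin{proof}
The map $\pi$ is defined outside a proper closed subset of $\Delta_m$. Choose $F_m$ vanishing on that subset. The form $\Omega$ has a pole along $\Delta_m$ and is regular on $U$, so no point of $\Delta_m^\circ$ is mapped into $U$. Hence no sequence in $T$ converges both in $U$ and to a point of $\Delta_m^\circ$. This proves (1).

In (2), if $m$ were zero then $\gamma(0)$ would lie in $T$. So $\gamma$ has a limit in $T_m$, namely the image of its leading coefficient in $\Delta_m$. Since $\gamma$ also converges in $U$, this limit is not in $\Delta_m^\circ$.
\end{proof}

We are free to multiply $F_m$ by any nonzero function on $\Delta_m$.

For $f\in\cM_p$, let $\cE_f$ be the vector bundle on $\bP^1$ obtained by extending $f^*TU$ over the punctures by means of the invariant vector fields of $T$.

\begin{lem}\label{free}
For $p$ outside a proper closed subvariety of $T$, the bundle $\cE_f$ is trivial for every $f\in\cM_p$.
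\end{lem}
\begin{proof}
The coordinates $z_i\circ f$ are rational functions of bounded degree. So $\bigcup_p\cM_p$ is a finite union of algebraic families with smooth bases. The orders at the punctures are constant in these families, so a tangent vector to a family gives a section of $\cE_f$. By generic smoothness, for $p$ outside a proper closed subvariety, these sections span the fiber of $\cE_f$ at $b_0$. All summands of $\cE_f$ then have nonnegative degree. Their total degree is zero, because $\Omega$ trivializes $\det\cE_f$.
\end{proof}

\section{Proof of Theorem \ref{main_thm}}\label{sec4}

We first locate the points at which a disk or a closed curve can meet $E$. The argument is combinatorial.

Fix an integer $K$, a constant $C$, and finite sets $N_0\subset N$ and $\cA_0\subset M\setminus\{0\}$. A \emph{configuration at $x$} consists of a set $S$ with at most $K$ elements, vectors $m_a\in N_0$ for $a\in S$, and real numbers $g(a,b)=g(b,a)$ for $a\neq b$, such that
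\begin{equation}\label{ultra}
g(a,c)\geq\min\{g(a,b),g(b,c)\}-C.
\end{equation}
An element $a$ is \emph{tied} if some $\mu\in\cA_0$ satisfies
\begin{equation}\label{tied}
\langle\mu,m_a\rangle=0,\qquad\Big|\Big\langle\mu,\ x+\sum_{b\neq a}g(a,b)m_b\Big\rangle\Big|\leq C.
\end{equation}
For $B\subset S$ put $m_B=\sum_{a\in B}m_a$.

\begin{lem}\label{tree}
Let $R_0>0$. There is a constant $C'$ such that the following holds for general $x$, every configuration at $x$, and every subset $P\subset S$ whose complement consists of tied elements.
\begin{enumerate}
\item[(1)] If $P$ is empty, so is $S$.
\item[(2)] If $P=\{o\}$ and $g\geq0$, then $R_0\leq g(o,a)\leq C'(1+|x|)$ for all $a\neq o$. If moreover $S\neq\{o\}$, then $\langle\mu,x\rangle\langle\mu,m_S\rangle<0$ for some $\mu$ in a finite subset of $M\setminus\{0\}$. This subset depends only on $K$, on $\cA_0$ and on the values allowed for $m_a$ with $a\neq o$.
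\item[(3)] If $|P|\geq2$, $m_S=0$ and $|g|\leq C$ on $P$, then each $a\notin P$ satisfies $g(o,a)\geq R_0$ for some $o\in P$.
\end{enumerate}
\end{lem}
\begin{proof}
We write $O(1)$ for quantities bounded in terms of $K,C,N_0,\cA_0$. Replace $g(a,b)$ by the maximum, over all chains from $a$ to $b$, of the least value of $g$ on consecutive elements. This changes $g$ by at most $KC$. So we may assume that (\ref{ultra}) holds without the constant, and that (\ref{tied}) holds with $O(1)$ in place of $C$.

We split $S$ recursively into \emph{clusters}, starting from $S$ itself. If a cluster $B$ has at least two elements, let $\tau_B$ be the minimum of $g$ on $B$. The relation $g>\tau_B$ divides $B$ into at least two classes. Let the \emph{children} $B_1,B_2$ of $B$ be one class and its complement. Then $g=\tau_B$ between $B_1$ and $B_2$. For a cluster $B$ and $c\notin B$, the number $g(B,c)=g(a,c)$ does not depend on $a\in B$. Put
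$$x_B=x+\sum_{c\notin B}g(B,c)m_c.$$
Then $x_S=x$ and $x_{B_1}=x_B+\tau_Bm_{B_2}$, and likewise for $B_2$. Hence
\begin{equation}\label{vertex}
q_B:=x_B+\tau_Bm_B=x_{B_1}+\tau_Bm_{B_1}=x_{B_2}+\tau_Bm_{B_2}.
\end{equation}

Say that $B$ is \emph{tied by} $\mu\in M\setminus\{0\}$ if $\mu$ is bounded, $\langle\mu,m_B\rangle=0$ and $\langle\mu,x_B\rangle=O(1)$. By (\ref{vertex}), if a child of $B$ is tied by $\mu$, then
\begin{equation}\label{onwall}
\langle\mu,q_B\rangle=O(1).
\end{equation}
This has two consequences.
\begin{enumerate}
\item[(a)] If a child of $B$ is tied by $\mu$ and $\langle\mu,m_B\rangle=0$, then $B$ is tied by $\mu$.
\item[(b)] If both children are tied, by $\mu_1$ and $\mu_2$, then $B$ is tied.
\end{enumerate}
For (b), we may assume by (a) that $\langle\mu_1,m_B\rangle\neq0$. Then $\mu_1$ does not vanish on $m_{B_2}$, so $\mu_1$ and $\mu_2$ are linearly independent. Thus $B$ is tied by $\langle\mu_1,m_B\rangle\mu_2-\langle\mu_2,m_B\rangle\mu_1$.

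We apply these rules at most $K$ times, so all bounds remain uniform. In particular, every cluster disjoint from $P$ is tied, by a covector built from the data of its own elements. On the other hand, $S$ is not tied when $x$ is general, because $x_S=x$. This proves (1).

For (2), let $S=S_0\supset S_1\supset\ldots\supset S_l=\{o\}$ be the clusters containing $o$. For $j<l$, the cluster $S_j\setminus S_{j+1}$ is tied by some $\mu_j$. No $S_j$ is tied, since otherwise $S$ would be tied by (b). By (a), the integer $\langle\mu_j,m_{S_j}\rangle$ is therefore nonzero. By (\ref{onwall}),
\begin{equation}\label{length}
\tau_{S_j}\langle\mu_j,m_{S_j}\rangle=-\langle\mu_j,x_{S_j}\rangle+O(1).
\end{equation}
Take $j=0$ and recall that $\tau_S\geq0$. For general $x$, we find that $\tau_S$ is as large as we like and that $\langle\mu_0,x\rangle\langle\mu_0,m_S\rangle<0$. Since $x_{S_{j+1}}=x_{S_j}+\tau_{S_j}m_{S_j\setminus S_{j+1}}$, induction on $j$ in (\ref{length}) bounds every $\tau_{S_j}$ by a multiple of $1+|x|$. Finally $g(o,a)=\tau_{S_j}\geq\tau_S$ for $a\in S_j\setminus S_{j+1}$.

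For (3), rule (a) and $m_S=0$ show that neither child of $S$ is tied. So both children meet $P$, and $\tau_S=O(1)$. Now let $B$ be any cluster containing two elements of $P$. Then $\tau_B$ and the numbers $g(B,c)$ lie between $\tau_S$ and $O(1)$, so $q_B=x+O(1)$. By (\ref{onwall}), neither child of $B$ is tied, and so both meet $P$. It follows that $S$ is partitioned into clusters which each contain exactly one element of $P$, with $g=O(1)$ between different ones. Each of these, with the function $\max\{g,0\}=g+O(1)$, is a configuration at $x$ for a larger constant $C$. Apply (2) to it.
\end{proof}

\begin{prop}\label{disks}
Fix $m\in N$, a degree $d$ and a constant $C$. For general $x$, every disk $u$ of type $(m,d)$ with $|\Log u-x|\leq C$ on $S^1$ has the following properties.
\begin{enumerate}
\item[(1)] If $m=0$, then $d=0$.
\item[(2)] If $m\neq0$, then $F_m$ does not vanish at the leading coefficient of $u$ at $0$, and $u^{-1}(E)\subset\{\delta\leq|w|\leq1/4\}$. Here $\delta>0$ depends continuously on $x$ and is independent of $u$.
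\item[(3)] If $d\neq0$, then $\langle\mu,x\rangle\langle\mu,m+\nu(d)\rangle<0$ for some $\mu$ in a finite set $\cA(d)\subset M\setminus\{0\}$ which does not depend on $m$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S$ be $u^{-1}(E)$, together with the point $o=0$ if $m\neq0$. Let $m_a$ be the order of $u$ at $a\in S$. The size of $S$ and the vectors $m_a$ for $a\neq o$ are bounded in terms of $d$. As in \cite{CO}, factor
$$u(w)=h(w)\prod_{a\in S}\Big(\frac{w-a}{1-\bar aw}\Big)^{m_a}$$
with $h:\bD\to T$ holomorphic. By the maximum principle, $|\Log h-x|\leq C$ on $\bD$. Put
$$g(a,b)=-\log\Big|\frac{a-b}{1-\bar ba}\Big|\geq0.$$
The triangle inequality for the pseudo-hyperbolic distance gives (\ref{ultra}) with constant $\log2$. In the coordinate $(w-a)/(1-\bar aw)$, the leading coefficient of $u$ at $a$ is mapped by $\Log$ to
$$\Log h(a)+\sum_{b\neq a}g(a,b)m_b.$$
By Lemma \ref{amoeba}, the point $a$ is therefore tied whenever $F_{m_a}$ vanishes at that leading coefficient. By Lemma \ref{boundary}(2), this is the case for every $a\in u^{-1}(E)$, with a set $\cA_0$ that depends only on $d$. Lemma \ref{tree}(1) now gives (1) and the first claim of (2). Lemma \ref{tree}(2) gives the rest, since $g(o,a)=-\log|a|$ and $m_S=m+\nu(d)$.
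\end{proof}

\begin{prop}\label{spheres}
Given neighborhoods of $b_1,\ldots,b_k$, for general $x$ and $p\in L_x$ every $f\in\cM_p$ meets $E$ only at points of these neighborhoods.
\end{prop}
\begin{proof}
Choose a coordinate $\zeta$ with $b_0=\infty$. Let $P=\{b_1,\ldots,b_k\}$ and $S=P\cup f^{-1}(E)$, and let $m_a$ be the order of $f$ at $a$. Then $m_S=0$ and
$$f(\zeta)=p\prod_{a\in S}(\zeta-a)^{m_a}.$$
With $g(a,b)=-\log|a-b|$ we get a configuration at $x$. The points of $f^{-1}(E)$ are tied, as in the previous proof. Apply Lemma \ref{tree}(3).
\end{proof}

We now set up a family of Fredholm problems which contains both the open problem and the closed one. For $m\neq0$, let $\cD(m,d)\subset\cH(U_m)$ be the set of maps whose restriction to $\bD\setminus\{0\}$ is a disk of type $(m,d)$, and which send $\{1/2\leq|w|\leq1\}$ into $T$. Locally it is cut out by the tangency condition to $\Delta_m^\circ$ at $0$. Holomorphic sections of a bundle over $\bD$ can have any prescribed jet at $0$. So $\cD(m,d)$ is a complex Banach manifold, and its tangent space at $u$ consists of the holomorphic sections of $u^*TU_m(-\log\Delta_m^\circ)$.

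Put $v=m+\nu(d)$. Each $u\in\cD(m,d)$ has a unique factorization
\begin{equation}\label{factor}
u(w)=\reg(u)(w)\cdot w^m\prod_{a\in u^{-1}(E)}(w-a)^{m_a},\qquad\reg(u)\in\cH(T).
\end{equation}
For $|w|\geq1/2$ this reads
\begin{equation}\label{factor2}
u=\reg(u)\cdot w^v\exp\varphi_u,\qquad\varphi_u(w)=\sum_{a\in u^{-1}(E)}m_a\log(1-a/w).
\end{equation}
Thus $\log\reg(u)$ and $\varphi_u$ are the nonnegative and negative parts of the Laurent series of $\log(w^{-v}u)$. We regard $\varphi_u$ as an element of the Banach space $\cP$ of bounded holomorphic $N_\bC$-valued functions on $\{|w|>3/4\}$. It is given by a Cauchy integral over $\{|w|=5/8\}$. So $u\mapsto\varphi_u$ is holomorphic and has compact differential.

Choose a holomorphic frame of $u^*TU_m(-\log\Delta_m^\circ)$, and let $G$ be the loop which expresses it, along $S^1$, in terms of the invariant vector fields of $T$. By Lemma \ref{boundary}(1), $\det G$ extends to a nowhere zero function on $\bD$, so it has winding number zero. The differentials of $\reg$ and of $u\mapsto\varphi_u$ are
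\begin{equation}\label{differentials}
\xi\mapsto(G\xi)_+\quad\textrm{and}\quad\xi\mapsto(G\xi)_-.
\end{equation}
By Lemma \ref{orientation}, $\reg:\cD(m,d)\to\cH(T)$ is a holomorphic Fredholm map of index zero.

Now fix $k\geq1$, types $(m_1,d^1),\ldots,(m_k,d^k)$ with $m_i\neq0$, and a continuous real affine map $\Lambda=(\Lambda_1,\ldots,\Lambda_k):\cP^k\to\cH^k$. Define
$$\Phi_\Lambda:\prod_i\cD(m_i,d^i)\to\cH(T)^k,\qquad
\Phi_\Lambda(u)_i=\reg(u_i)\exp\big(-\Lambda_i(\varphi_{u_1},\ldots,\varphi_{u_k})\big).$$
Its differential is a compact perturbation of that of $\Phi_0$. So it is Fredholm of index zero, and we orient it by transporting the complex orientation along the path $\Phi_{s\Lambda}$. We regard $p\in T$ as a $k$-tuple of constant maps.

\begin{prop}\label{homotopy}
For general $x$ and $p\in L_x$, the set $\Phi_\Lambda^{-1}(p)$ is compact and
$$\deg(\Phi_\Lambda,p)=\prod_{i=1}^k\deg\big(\reg|_{\cD(m_i,d^i)},p\big).$$
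This number depends only on the chamber of $x$.
\end{prop}
\begin{proof}
We show that the solutions $(s,p,u)$ of $\Phi_{s\Lambda}(u)=p$ form a compact set, when $s\in[0,1]$ and $\Log p$ ranges over a compact subset of a chamber. The proposition then follows from Theorem \ref{degree}.

By (\ref{factor2}), the functions $\varphi_{u_i}$ are bounded in $\cP$ in terms of $d^i$ alone. So every solution satisfies $|\Log u_i-\Log p|\leq C$ on $S^1$, with $C$ independent of $s$ and $p$. By Proposition \ref{disks}(2), the sets $u_i^{-1}(E)$ lie in a fixed annulus $A=\{\delta\leq|w|\leq1/4\}$.

Take a sequence of solutions. After passing to a subsequence, $s$, $p$ and the divisors $u_i^*E_j$ on $A$ converge. Then $\varphi_{u_i}$ converges in $\cP$, and the equation shows that $\reg(u_i)$ converges in $\cH(T)$. By (\ref{factor}), the $T$-valued maps $w^{-m_i}u_i$ converge away from $A$.

Embed $U$ as a closed subvariety of an affine space. On an annulus slightly larger than $A$, the maps $u_i$ take values in $U$ and converge on the boundary. By the maximum principle they converge on the whole annulus, to a map into $U$. The limit of $u_i$ is thus a disk of type $(m_i,d^i)$, with the same bound on $S^1$. By Proposition \ref{disks}(2) it belongs to $\cD(m_i,d^i)$, and the convergence takes place in that space.
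\end{proof}

\begin{prop}\label{open}
For $m\neq0$, general $x$ and $p\in L_x$, the disks of type $(m,d)$ with boundary in $L_x$ and $u(1)=p$ form a compact set, and
$$c(L_x;m,d)=\deg\big(\reg|_{\cD(m,d)},p\big).$$
\end{prop}
\begin{proof}
These disks extend holomorphically across $S^1$ by reflection, and they lie in $\cD(m,d)$ by Proposition \ref{disks}(2). Take $k=1$ and
$$\Lambda(\varphi)=-\varphi^*+\varphi^*(1)-\varphi(1).$$
By (\ref{factor2}), $\Phi_\Lambda(u)$ is the unique $h\in\cH(T)$ with $\Log h=\Log u$ on $S^1$ and $h(1)=u(1)$. The map $h\mapsto(\Log h|_{S^1},\arg h(1))$ is a diffeomorphism from $\cH(T)$ to the product of $W^{3/2,2}(S^1,N_\bR)$ with the compact torus. Hence $\Phi_\Lambda$ is precisely the map that defines the boundary and point conditions. By (\ref{differentials}), its differential is the operator $A_1$ of (\ref{As}). By Lemma \ref{orientation}, our orientation is the standard one for the invariant spin structure of $L_x$. So $c(L_x;m,d)=\deg(\Phi_\Lambda,p)$, and Proposition \ref{homotopy} applies.
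\end{proof}

\begin{prop}\label{closed}
In the situation of Theorem \ref{main_thm}, for general $x$ and $p\in L_x$, the number of $f\in\cM_p$ with degree $d^i$ on $B_i$ for all $i$ is $\prod_i\deg(\reg|_{\cD(m_i,d^i)},p)$.
\end{prop}
\begin{proof}
Choose a coordinate $\zeta$ with $b_0=\infty$ and put $w_i=(\zeta-b_i)/\epsilon$. Here $\epsilon$ is so small that the disk $\{|w_i|\leq1\}$ lies in $B_i$. By Proposition \ref{spheres}, the curves in $\cM_p$ meet $E$ only in the disks $\{|w_i|<1/2\}$. Put $v_i=m_i+\nu(d^i)$, so that $\sum_iv_i=0$. Given $u_i\in\cD(m_i,d^i)$, define
$$\rho_i=w_i^{v_i}\exp\varphi_{u_i}(w_i).$$
This is a holomorphic $T$-valued function on $\{1/2<|w_i|<\infty\}$, and $\prod_i\rho_i$ tends to $1$ at $\infty$. Consider the equations
\begin{equation}\label{matching}
\reg(u_i)=p\prod_{j\neq i}\rho_j\quad\textrm{on }\{|w_i|\leq1\},\qquad i=1,\ldots,k.
\end{equation}
They have the form $\Phi_\Lambda(u)=p$, with the complex affine map
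$$\Lambda_i(\varphi_1,\ldots,\varphi_k)=\sum_{j\neq i}\big(v_j\log w_j+\varphi_j(w_j)\big)$$
for fixed branches of the logarithms.

If (\ref{matching}) holds, then each $u_i$ agrees with $p\prod_j\rho_j$ near its boundary. These maps glue to a curve $f\in\cM_p$ with degree $d^i$ on $B_i$.

Conversely, let $f$ be such a curve. Let $u_i$ be its restriction to $\{|w_i|\leq1\}$, and define $\reg(u_i)$ and $\rho_i$ by the same formulas. Then $f/\prod_j\rho_j$ extends to a holomorphic map $\bP^1\to T$, which must be the constant $p$. This gives (\ref{matching}). It also bounds $|\Log u_i-x|$ on the boundary, so $u_i\in\cD(m_i,d^i)$ by Proposition \ref{disks}(2). Thus $\Phi_\Lambda^{-1}(p)$ is the set of curves to be counted.

The same gluing identifies the kernel of $d\Phi_\Lambda$ at $f$ with the sections of $\cE_f$ that vanish at $\infty$. By Lemmas \ref{free} and \ref{amoeba}, this kernel is zero. Since $\Phi_\Lambda$ is holomorphic of index zero, each curve contributes $+1$ to its degree. Now apply Proposition \ref{homotopy}.
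\end{proof}

Propositions \ref{spheres}, \ref{open} and \ref{closed} together prove Theorem \ref{main_thm}.

\section{Applications to mirror symmetry}\label{sec5}

Call $x\in N_\bR$ \emph{irrational} if it lies in no rational hyperplane. For each type $(m,d)$, the point $\lambda x$ is then general for $\lambda\gg0$ and stays in one chamber. Write $c^x(m,d)$ for the resulting value of $c(L_{\lambda x};m,d)$. Let
$$\cR=\bZ[N][[t_1,\ldots,t_r]],$$
and write $y^e$ for the monomial of $e\in N$. In the SYZ picture, $y$ is the coordinate on a chart of the mirror and $t$ records curve classes. The generating functions of disks are $\vartheta_0^x=1$ and
$$\vartheta_m^x=\sum_dc^x(m,d)\,t^dy^{m+\nu(d)}\in\cR,\qquad m\neq0.$$
Let $\Tr:\cR\to\bZ[[t]]$ take the coefficient of $y^0$.

\begin{lem}\label{trace}
We have $\vartheta_m^x\equiv y^m$ modulo $(t_1,\ldots,t_r)$, and $\Tr\vartheta_m^x=0$ for $m\neq0$. For $k\geq2$ and nonzero $m_1,\ldots,m_k$,
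$$\Tr(\vartheta_{m_1}^x\cdots\vartheta_{m_k}^x)=\sum_d\GW(m_1,\ldots,m_k;d)\,t^d.$$
If $h\in\cR$ satisfies $\Tr(h\vartheta_e^x)=0$ for all $e\in N$, then $h=0$.
\end{lem}
\begin{proof}
The only disk of type $(m,0)$ with boundary on a fiber and $u(1)=p$ is $pw^m$, and it is regular. By Proposition \ref{disks}(3), there are no disks with $m\neq0$ and $m+\nu(d)=0$. The displayed formula is Theorem \ref{main_thm}. Finally, if $t^dy^e$ is a term of $h$ of lowest total degree in $t$, then $t^d$ occurs in $\Tr(h\vartheta_{-e}^x)$.
\end{proof}

We recall the mirror algebra of Keel and Yu (Theorem 1.2 in \cite{KY}). Suppose that $X\setminus U$ has simple normal crossings. There is a commutative algebra $A$ over the monoid ring $\bZ[NE(X)]$ of effective curve classes, with a basis $\{\theta_m\}_{m\in N}$ and unit $\theta_0$, which has the following property. For $k\geq2$ and nonzero $m_i$, the coefficient of $\theta_0$ in $\theta_{m_1}\cdots\theta_{m_k}$ is the sum of the monomials $z^{[f]}$ over all $d$ and all $f\in\cM_p$, for general $p$ and $b_i$. In \cite{KY} the orders $m_i$ are imposed as tangency conditions on a blowup of $X$. This gives the same curves, because for general $p$ they meet the boundary divisors at general points.

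Let $\overline{E}_j$ be the closure of $E_j$ in $X$, and map $\bZ[NE(X)]$ to $\bZ[t^{\pm1}]$ by $z^\beta\mapsto\prod_jt_j^{\beta\cdot\overline{E}_j}$. Let $a(m)\in\bZ^r_{\geq0}$ be the vector of intersection numbers with the $\overline{E}_j$ of a general arc of order $m$. A curve of degree $d$ as above then has $z^{[f]}\mapsto t^{d+\sum_ia(m_i)}$.

\begin{thm}\label{mirror}
For every irrational $x$, the linear map
$$\iota:A\otimes_{\bZ[NE(X)]}\bZ[t^{\pm1}]\to\cR[t^{-1}],\qquad\theta_m\mapsto t^{a(m)}\vartheta_m^x,$$
is an injective homomorphism of algebras. If $x'$ is also irrational, there is a unique continuous $\bZ[[t]]$-algebra automorphism of $\cR$ which sends $\vartheta_m^x$ to $\vartheta_m^{x'}$ for all $m$. It preserves $\Tr$.
\end{thm}
\begin{proof}
By Lemma \ref{trace}, the $\vartheta_m^x$ form a topological basis of $\cR$ over $\bZ[[t]]$. In particular $\iota$ is injective. By the same lemma, $\Tr(\iota(\alpha_1)\cdots\iota(\alpha_k))$ is the coefficient of $\theta_0$ in $\alpha_1\cdots\alpha_k$. Using this for $k=2$ and $k=3$, we see that
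$$h=\iota(\alpha_1\alpha_2)-\iota(\alpha_1)\iota(\alpha_2)$$
satisfies $\Tr(h\vartheta_e^x)=0$ for all $e$. So $h=0$.

The continuous linear bijection $\vartheta_m^x\mapsto\vartheta_m^{x'}$ preserves the traces of products of any number of elements, since these are closed invariants. The same argument shows that it is multiplicative.
\end{proof}

Thus holomorphic disks give formal torus charts on the Keel-Yu mirror, and the automorphisms in the theorem are the wall-crossing maps between them. Conversely, each open invariant can be read off from the multiplication.

\begin{thm}\label{recursion}
Fix an irrational $x$, a vector $m\neq0$ and a degree $d$. Let $e\in N$ be a lattice point nearest to $\lambda x$, where $\lambda\gg0$, and put $e'=e+m+\nu(d)$. Then $c^x(m,d)$ is the coefficient of $t^d\vartheta_{e'}^x$ in $\vartheta_m^x\vartheta_e^x$, and
$$c^x(m,d)=\GW(m,e,-e';d)-\sum_{d'\leq d,\ d'\neq d}c^x(m,d')\,\GW\big(e+m+\nu(d'),-e';d-d'\big).$$
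\end{thm}
\begin{proof}
Work modulo the monomials $t^{d'}$ with $d'\not\leq d$. Let $e''$ be $e$ or one of the vectors $e+m+\nu(d')$ with $d'\leq d$. For $0\neq d''\leq d$ and $\mu\in\cA(d'')$, the numbers $\langle\mu,x\rangle$ and $\langle\mu,e''+\nu(d'')\rangle$ have the same sign when $\lambda\gg0$. By Proposition \ref{disks}(3), we get $\vartheta_{e''}^x\equiv y^{e''}$. Hence
$$\vartheta_m^x\vartheta_e^x\equiv\sum_{d'\leq d}c^x(m,d')\,t^{d'}y^{e+m+\nu(d')}\equiv\sum_{d'\leq d}c^x(m,d')\,t^{d'}\vartheta^x_{e+m+\nu(d')}.$$
This is the first claim. For the second, multiply by $\vartheta_{-e'}^x$, apply $\Tr$ and take the coefficient of $t^d$. Then use Lemma \ref{trace} and $\GW(e',-e';0)=1$.
\end{proof}

Now let $\mathcal{X}$ be a skew-symmetric $X$-cluster variety, possibly with frozen variables. Suppose that its ring of functions is finitely generated, that the spectrum $U$ of this ring is smooth, and that $\mathcal{X}\to U$ is an open immersion. Keel and Yu \cite{KY} prove that the structure constants of $A$, with all $z^\beta$ set to $1$, are those of the theta basis of Gross, Hacking, Keel and Kontsevich \cite{GHKK}. Take $T$ to be a seed torus, and identify $N$ with the lattice of exponents of the scattering diagram of that seed, as in \cite{KY}. Assume that the $\nu_j$ are linearly independent. This is the injectivity assumption of \cite{GHKK}, and it lets us set $t=1$ without losing information.

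\begin{cor}\label{cluster}
In this situation, $\vartheta_m^x|_{t=1}$ is the sum over broken lines in the cluster scattering diagram with initial exponent $m$ and endpoint $x$. The wall-crossing maps of Theorem \ref{mirror} are the path-ordered products of that diagram.
\end{cor}
\begin{proof}
By Theorems \ref{mirror} and \ref{recursion}, $c^x(m,d)$ is the coefficient of $\theta_{e'}$ in $\theta_m\theta_e$. By Section 6 of \cite{GHKK}, this is the weighted number of pairs of broken lines with initial exponents $m$ and $e$, with a common endpoint near $e'$, and with final exponents adding up to $e'$.

Only finitely many walls can contribute to a total change of exponent by $\nu(d)$. For $\lambda\gg0$, the endpoint and the final exponent of the second line lie on the same side as $x$ of the hyperplanes spanned by these walls. Traced back from its endpoint, the second line therefore meets none of them, so it is straight. We are left with the broken lines with initial exponent $m$ and final exponent $m+\nu(d)$ that end in the chamber of $x$. This proves the first claim. The second follows because path-ordered products carry the broken line sums at $x$ to those at $x'$.
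\end{proof}

We turn to superpotentials. Suppose that $X$ is a Fano manifold and that $D=X\setminus U$ is the anticanonical divisor with $\mathrm{div}\,\Omega=-D$. We do not assume normal crossings. Let $D_1,\ldots,D_l$ be the components of $D$. A divisor along which $\Omega$ has a pole is toric (see \cite{GHK}). So $D_i$ is the birational transform of $\Delta_{m_i}$ for a primitive vector $m_i\in N$.

The group $H_2(X,L_x)=H_2(X,T)$ has a basis $\beta_1,\ldots,\beta_l,\gamma_1,\ldots,\gamma_r$ dual to the divisors $D_i$ and $\overline{E}_j$. The Maslov index of a class $\beta$ is $2\beta\cdot D$ \cite{A07}. For $\beta$ of Maslov index two, let $\overline{\cM}_1(L_x,\beta)$ be the space of stable disks with one boundary marked point. When it has no boundary, let $c_\beta$ be the virtual degree of its evaluation map to $L_x$, as in \cite{C}. The mirror superpotential is $\sum_\beta c_\beta Z_\beta$. Here $Z_\beta$ is multiplicative in $\beta$, and we write $Z_{\beta_i}=q_iy^{m_i}$ and $Z_{\gamma_j}=t_jy^{\nu_j}$. For irrational $x$, let $W^x$ be this series with each coefficient computed on $L_{\lambda x}$ for $\lambda\gg0$.

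\begin{thm}\label{fano}
Fix a class $\beta$ of Maslov index two. For general $x$, the space $\overline{\cM}_1(L_x,\beta)$ consists of smooth disks. It is empty unless $\beta=\beta_i+\sum_jd_j\gamma_j$ for some $i$ and some $d\in\bZ^r_{\geq0}$, and in that case $c_\beta=c(L_x;m_i,d)$. Hence, for irrational $x$,
$$W^x=q_1\vartheta_{m_1}^x+\ldots+q_l\vartheta_{m_l}^x.$$
\end{thm}
\begin{proof}
Disk components meet $D$ nonnegatively, and nonconstant spheres meet it positively. So exactly one component of a stable disk in class $\beta$ has intersection number $1$ with $D$, and all other nonconstant components are disks in $U$. There are finitely many classes of spheres with $c_1=1$, so the degrees of these disks in $U$ are bounded in terms of $\beta$. By Proposition \ref{disks}(1) they lie in $T$, and then they are constant. So there is only one nonconstant component. Spheres with $c_1=1$ are not free, so they sweep out a proper subvariety, which misses $L_x$ by Lemma \ref{amoeba}. The stable disk is therefore a single smooth disk $u$.

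Parametrize $u$ so that $u(0)\in D$ and the marked point is $1$. Its order $m$ at $0$ is nonzero and bounded in terms of $\beta$. By Proposition \ref{disks}(2), near $0$ we have $u=\pi\circ\tilde u$ with $\tilde u(0)\in\Delta_m^\circ$. Let $\sigma$ be a local equation of $D$ at $u(0)$. The function $\sigma\circ\pi$ vanishes on $\Delta_m$, and its composition with $\tilde u$ has a simple zero. So $m$ is primitive and $\sigma\circ\pi$ is a local equation of $\Delta_m$. It follows that $\pi$ pulls back the local volume form $\sigma\Omega$ to a local volume form. Thus $\pi$ is a local isomorphism at $\tilde u(0)$. Hence $m=m_i$ for some $i$, and $u(0)\notin\overline{E}$. So $u$ is a disk of type $(m_i,d)$, and $\beta=\beta_i+\sum_jd_j\gamma_j$.

Conversely, we may choose $F_{m_i}$ so that $U_{m_i}$ is an open subset of $X$. Then every disk counted by $c(L_x;m_i,d)$ extends to a disk in class $\beta$. The two moduli spaces coincide, and so do their deformation theories.
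\end{proof}

\noindent\textbf{Example: The quadric.} Let $n\geq3$ and let $F$ be a general quadratic form in $z_0,\ldots,z_{n-1}$. Take
$$X=\{ab=F(z)\}\subset\bP^{n+1},\qquad D=\{z_0\cdots z_{n-1}=0\}.$$
The torus $T=\{a\neq0\}\subset U$ has coordinates $z_1/z_0,\ldots,z_{n-1}/z_0,a/z_0$. The divisor $E$ is irreducible, with $\nu=(0,\ldots,0,1)$. The component $\{z_i=0\}$ of $D$ has $m_i$ equal to the $i$-th basis vector for $i\geq1$, and $m_0=(-1,\ldots,-1)$. Choose an irrational $x$ with $x_1,\ldots,x_{n-1}>0$, so that the term $z_0^2$ dominates $F$ on $L_{\lambda x}$.

Apply Theorem \ref{main_thm} with $k=2$, $(b_0,b_1,b_2)=(1,0,\infty)$ and $d^2=0$. On a curve of order $m_i$ at $0$, the homogeneous coordinate $z_i$ is a multiple of $w$ and the other $z_j$ are constant. The coordinate $a$ is a polynomial of degree $d$ with all its roots in the unit disk. The curve lies in $U$ exactly when this polynomial divides the quadratic $F(z(w))$. By Rouch\'e's theorem, that quadratic has no root in the unit disk if $i\geq1$, and it has two, which are distinct, if $i=0$. So $\vartheta^x_{m_i}=y_i$ for $i\geq1$, and $c^x(m_0,d)=\binom{2}{d}$. With $q_i=t=1$, Theorem \ref{fano} gives
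$$W^x=y_1+\ldots+y_{n-1}+\frac{(1+y_n)^2}{y_1\cdots y_n}.$$
This is the Laurent polynomial mirror of the quadric in Przyjalkowski \cite{P}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AAK} M. Abouzaid, D. Auroux and L. Katzarkov, \emph{Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES 123 (2016).

\bibitem{A07} D. Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem{BCHL} S. Bardwell-Evans, M.-W. Cheung, H. Hong and Y.-S. Lin, \emph{Scattering diagrams from holomorphic discs in log Calabi-Yau surfaces}, arXiv preprint (2021).

\bibitem{BF} P. Benevieri and M. Furi, \emph{A simple notion of orientability for Fredholm maps of index zero between Banach manifolds and degree theory}, Ann. Sci. Math. Qu\'ebec 22 (1998).

\bibitem{C} K. Chan, \emph{A formula equating open and closed Gromov-Witten invariants and its applications to mirror symmetry}, Pacific J. Math. 254 (2011).

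\bibitem{CLL} K. Chan, S.-C. Lau and N. C. Leung, \emph{SYZ mirror symmetry for toric Calabi-Yau manifolds}, J. Differential Geom. 90 (2012).

\bibitem{CLLT} K. Chan, S.-C. Lau, N. C. Leung and H.-H. Tseng, \emph{Open Gromov-Witten invariants, mirror maps, and Seidel representations for toric manifolds}, Duke Math. J. 166 (2017).

\bibitem{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem{F} F. Forstneri\v{c}, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem{GHK} M. Gross, P. Hacking and S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

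\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{GS} M. Gross and B. Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

\bibitem{J} S. Johnston, \emph{Comparison of non-archimedean and logarithmic mirror constructions via the Frobenius structure theorem}, arXiv preprint (2022).

\bibitem{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem{NNU} T. Nishinou, Y. Nohara and K. Ueda, \emph{Toric degenerations of Gelfand-Cetlin systems and potential functions}, Adv. Math. 224 (2010).

\bibitem{PT} J. Pascaleff and D. Tonkonog, \emph{The wall-crossing formula and Lagrangian mutations}, Adv. Math. 361 (2020).

\bibitem{P} V. Przyjalkowski, \emph{Hori-Vafa mirror models for complete intersections in weighted projective spaces and weak Landau-Ginzburg models}, Cent. Eur. J. Math. 9 (2011).

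\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).

\bibitem{T} D. Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau-Ginzburg potentials}, arXiv:1801.06921.

\bibitem{VW} S. Venugopalan and C. T. Woodward, \emph{Tropical disk potential for almost toric manifolds}, arXiv:2604.03161.

\bibitem{WN} D. Witt Nystr\"om, \emph{Okounkov bodies and the K\"ahler geometry of projective manifolds}, arXiv preprint (2015).

\bibitem{YY} Z. Yu and H. Yuan, \emph{Family Floer SYZ mirror algorithm for the Grassmannian $Gr(2,4)$}, arXiv:2607.03843.

\end{thebibliography}

\end{document}
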